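# On the global monodromy of $A$-hypergeometric functions and the classification of its invariant subspaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the algebra spanned by the global monodromy of an $A$-hypergeometric system, regular or irregular, for every parameter $\beta$. It is given by the morphisms between combinatorial intersection cohomology sheaves on the faces of the Newton polytope. This classifies all monodromy invariant subspaces of solutions and gives the composition factors with their multiplicities. For nonresonant $\beta$ we also find the irreducible subspaces, the indecomposable summands and a criterion for semisimplicity. A conjecture of Fernández-Fernández on subspaces attached to facets follows for all $\beta$, resonant or not.

## 1. Introduction

Let $A=(a_1\cdots a_n)\in\mathbb Z^{d\times n}$ have nonzero columns that generate $\mathbb Z^d$, and let $\beta\in\mathbb C^d$. Write $D$ for the Weyl algebra in $x_1,\dots,x_n$. The $A$-hypergeometric system $M_A(\beta)$ of [GKZ1] is the quotient of $D$ by the left ideal generated by
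$$\partial^{w}-\partial^{w'}\qquad(w,w'\in\mathbb N^n,\ Aw=Aw')$$
and
$$E_\ell-\ell(\beta),\qquad E_\ell=\sum_j\ell(a_j)x_j\partial_j,$$
where $\ell$ runs over the linear forms on $\mathbb C^d$. The system is holonomic [Ado]. It is regular if $A$ is *homogeneous*, that is, if its columns lie on a hyperplane missing the origin [Ho]. The parameter is *nonresonant* if $\beta\notin\mathbb Z^d+\mathbb CF$ for every proper face $F$ of the cone spanned by $A$.

The solutions form a local system on the complement $U$ of a hypersurface, described in Section 3. Fix $x^0\in U$, let $V$ be the space of solutions at $x^0$, and put $G=\pi_1(U,x^0)$. A central problem of the theory is to describe $V$ as a representation of $G$.

For homogeneous $A$ and nonresonant $\beta$, this representation is irreducible [GKZ2]. Explicit matrices are known for special homogeneous $A$ [Be2, SV]. The irreducibility of the $D$-module was settled in [Be1, Sa, SW], and its composition factors were studied in [Fa, RW].

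In the irregular case the $D$-module does not control the invariant subspaces. Adolphson expected nonresonance to force irreducible monodromy there too, but Fernández-Fernández [FF] found counterexamples. Besides computing characteristic polynomials of local monodromies (see also [AET]), she conjectured that each facet of the Newton polytope that misses the origin gives an invariant subspace. Matsubara-Heo [MH, Section 2.3] then decomposed the monodromy along the facets in the setting of GG systems, where $\beta$ is a variable. This produces the conjectured subspaces and describes $V$ for generic $\beta$. At special parameters, even nonresonant ones, such a decomposition can fail (Example 6.4).

We determine the linear span of the monodromy group, and hence all invariant subspaces, with no hypothesis on $A$ or $\beta$ (Theorem 5.2). The answer is combinatorial, and it includes the parameters at which the rank jumps. We do not compute the matrices of individual loops.

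Section 2 introduces a finite poset attached to $(A,\beta)$ and certain sheaves on it. In Section 3 we build solutions from the regular systems attached to faces. Section 4 shows that $V$ is glued from these regular systems (Theorem 4.1). In Section 5 we prove that the monodromy spans all the operators that respect the gluing. Section 6 contains the applications: the conjecture of [FF] for every $\beta$ (Corollary 6.1), the reducibility of $V$ for every nonhomogeneous $A$ (Corollary 6.2), and explicit answers for nonresonant $\beta$ (Theorem 6.3).

Several tools are borrowed. We use Euler–Koszul modules [MMW], written as families of functions as in [BH], and the pure sheaves of [BBFK, BL]. Pure sheaves built from semigroup rings occur in the work of Borisov and Mavlyutov [BM]. Series like (3.3) below are used in [MH, FM]. The form of the answer is suggested by the toric Koszul duality of Braden and Lunts [BrL], which the proofs do not use.

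## 2. On certain sheaves attached to the faces of $\Delta_A$

We identify a subset $J\subseteq\{1,\dots,n\}$ with the corresponding set of columns, and write $\operatorname{pos}(J)$ for the cone it spans. Let $\Delta_A$ be the convex hull of $A$ and the origin. A face of $\Delta_A$ or of $\operatorname{pos}(A)$ is identified with the set of columns it contains.

Let $\Gamma_A$ be the set of faces of $\Delta_A$ that miss the origin, including $\emptyset$. The cones $\operatorname{pos}(\sigma)$, $\sigma\in\Gamma_A$, form a fan with support $\operatorname{pos}(A)$. The letter $\tau$ always denotes a facet in $\Gamma_A$, and $\ell_\tau$ is the linear form equal to $1$ on $\tau$. We write $\operatorname{vol}_L$ for volume normalized with respect to a lattice $L$, with $\operatorname{vol}(\emptyset)=1$.

If $F$ is the smallest face of $\operatorname{pos}(A)$ containing $\sigma$, then $\sum_{j\in\sigma}a_j$ lies in the relative interior of $\operatorname{pos}(F)$. Therefore
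$$\mathbb NA+\mathbb Z\sigma=\mathbb NA+\mathbb ZF.\tag{2.1}$$
We call $\sigma$ *interior* if $F=A$.

**Definition 2.1.** Put $\Lambda=\mathbb Z^d-\beta$. Let $P$ be the finite set of pairs $p=(\sigma,\gamma)$, where $\sigma\in\Gamma_A$ and $\gamma$ is a coset of $\mathbb Z\sigma$ contained in $\Lambda\cap\mathbb C\sigma$. Order $P$ by inclusion in both entries. Let $Z\subseteq P$ consist of the pairs for which $\gamma$ meets $\mathbb NA-\beta$.

The elements $q\ge(\sigma,\gamma)$ correspond bijectively to the faces in $\Gamma_A$ that contain $\sigma$. The maximal elements are the pairs $(\tau,\gamma)$, and each $\tau$ occurs in $[\mathbb Z^d:\mathbb Z\tau]$ of them. By (2.1), every pair with $\sigma$ interior lies in $Z$. Thus $Z$ contains all maximal elements, and $Z=P$ when $\beta$ is nonresonant.

Let $R$ be the ring of formal power series at the origin of $\mathbb C^d$, and $\mathfrak m$ its maximal ideal. Let $R_\sigma$ be the quotient ring of power series on $\mathbb C\sigma$. For an $R$-module $N$, put $\overline N=N/\mathfrak mN$.

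A *sheaf* $\mathcal F$ on $P$ consists of finitely generated $R_\sigma$-modules $\mathcal F_p$, for $p=(\sigma,\gamma)$, with compatible $R$-linear restrictions $\mathcal F_p\to\mathcal F_q$ for $q\le p$. We put
$$H^0(\mathcal F)=\varprojlim_{p}\mathcal F_p,\qquad H^0_Z(\mathcal F)=\{s\in H^0(\mathcal F):s_p=0\text{ for }p\notin Z\},$$
$$\mathcal F(\partial p)=\varprojlim_{q<p}\mathcal F_q,\qquad K_p(\mathcal F)=\ker\big(\overline{\mathcal F_p}\to\overline{\mathcal F(\partial p)}\big).$$
The sheaf is *pure* if each $\mathcal F_p$ is free over $R_\sigma$ and surjects onto $\mathcal F(\partial p)$. Sections of a pure sheaf over a lower subset of $P$ extend to $P$, one element at a time.

For $p=(\sigma,\gamma)$ we define a pure sheaf $\mathcal L^p$ inductively. Put $\mathcal L^p_q=0$ unless $q\geq p$, and put $\mathcal L^p_p=R_\sigma$. For $q=(\sigma',\gamma')>p$, let $\mathcal L^p_q$ be a minimal free $R_{\sigma'}$-cover of $\mathcal L^p(\partial q)$.

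**Remark 2.2.** The sheaf $\mathcal L^p$ is the completion of the combinatorial intersection cohomology sheaf on the star of $\sigma$. We use the following results of [BBFK, Sections 1–4]; see also [BL].

1. The rank $g(p,q)$ of $\mathcal L^p_q$ is the value at $1$ of Stanley's toric $g$-polynomial of the interval of faces $[\sigma,\sigma']$.
2. If $\sigma$ is interior, its star projects to a complete fan in $\mathbb R^d/\mathbb R\sigma$, with toric variety $X_\sigma$. Then $\overline{H^0(\mathcal L^p)}\cong IH^*(X_\sigma)$.
3. If $\sigma$ is interior and $t\ge p$ is maximal, the sections of $\mathcal L^p$ over $P\setminus\{t\}$ form a free $R$-module. This holds because the complement of the support of the remaining fan is convex.

The next lemma is the decomposition theorem [BBFK, Theorem 2.3], adapted to $P$.

**Lemma 2.3.** *A pure sheaf $\mathcal F$ is isomorphic to $\bigoplus_p\mathcal L^p\otimes K_p(\mathcal F)$. The simple $\operatorname{End}(\mathcal F)$-modules are the nonzero $K_p(\mathcal F)$, and these are pairwise nonisomorphic.*

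*Proof.* Over a local ring, a surjection from a finite free module is the direct sum of a minimal cover and a zero map. By induction on $P$, a pure sheaf is therefore determined up to isomorphism by the numbers $\dim K_p$. Since $\dim K_q(\mathcal L^p)=\delta_{pq}$, the decomposition follows.

In particular, $\operatorname{End}(\mathcal F)\to\prod_p\operatorname{End}K_p(\mathcal F)$ is surjective. An endomorphism that induces the identity on every $K_p$ is invertible, by induction and Nakayama's lemma. So the kernel of this surjection is the Jacobson radical. ∎

**Notation 2.4.** Define integers $\kappa_p$ recursively by
$$\sum_{q\le p}g(q,p)\,\kappa_q=\operatorname{vol}_{\mathbb Z\sigma}(\sigma),\qquad p=(\sigma,\gamma).\tag{2.2}$$
Put $I_p=\overline{H^0_Z(\mathcal L^p)}$, and let $H_{pq}$ be the image of $\operatorname{Hom}(\mathcal L^p,\mathcal L^q)$ in $\operatorname{Hom}_{\mathbb C}(I_p,I_q)$.

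These data are obtained from the fan and from $Z\subseteq P$ by finite computations with graded modules over a polynomial ring. The stalks at nonmaximal elements are $R$-torsion, so
$$\dim I_p\ \ge\ \operatorname{rank}_RH^0_Z(\mathcal L^p)\ \ge\ \#\{t\ge p:\ t\text{ maximal}\}\ \geq 1.\tag{2.3}$$

## 3. Series solutions attached to the faces of $\Delta_A$

Let $Y\subseteq\operatorname{Spec}\mathbb C[\partial]$ be the union of the cones $Y_\tau=\operatorname{Spec}\mathbb C[\mathbb N\tau]$. Let $U_\tau$ be the set of $x\in\mathbb C^n$ for which the linear forms $\sum_j\ell(a_j)x_j\partial_j$, as $\ell$ varies, have no common zero on $Y_\tau\setminus\{0\}$. This is the complement of the zero set of the principal determinant $\mathcal E_\tau$ [GKZ3, Chapter 10]. We put $U=\bigcap_\tau U_\tau$.

Let $Q$ be a $\Lambda$-graded $\mathbb C[\partial]$-module, with $\deg\partial_j=a_j$. The $D$-module $D\otimes_{\mathbb C[\partial]}Q=\mathbb C[x]\otimes Q$ has commuting $D$-linear endomorphisms $\theta_\ell$, defined by
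$$\theta_\ell(e)=\ell(u)e+\sum_j\ell(a_j)x_j\otimes\partial_je\qquad(e\in Q_u).$$
We let each linear form $\ell$ act as $\theta_\ell$, write $\mathbb C[\theta]$ for the polynomial ring so obtained, and put
$$M_k(Q)=(D\otimes Q)/(\theta)^k,\qquad\mathcal S(Q)=\bigcup_k\operatorname{Hom}_D(M_k(Q),\mathcal O^{an}_{x^0}).$$
Setting $x=x^0$ makes $Q$ itself a $\mathbb C[\theta]$-module. We put $\widehat Q=R\otimes_{\mathbb C[\theta]}Q$.

Suppose that $S\subseteq\Lambda$ is stable under adding the $a_j$ with $j\in J$. Let $Q(S,J)$ have basis $(e_u)_{u\in S}$, with $\partial_je_u=e_{u+a_j}$ for $j\in J$ and $\partial_je_u=0$ otherwise. We abbreviate the associated objects to $M_k(S,J)$, $\mathcal S(S,J)$ and $\widehat Q(S,J)$.

An element of $\mathcal S(S,J)$ is a family $(\Phi_u)_{u\in S}$ of germs of functions of $x_J$, with $\partial_j\Phi_u=\Phi_{u+a_j}$ for $j\in J$. The family is required to be killed by a power of $\mathfrak m$, which acts by
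$$(\theta_\ell\Phi)_u=(E_\ell+\ell(u))\Phi_u.$$
Note that $M_A(\beta)=M_1(\mathbb NA-\beta,A)$.

Call $Q$ *admissible* if it is finitely generated and, for a good filtration by order, $\operatorname{gr}Q$ is supported in $Y$. This class is closed under subquotients and extensions. It contains the finitely generated graded modules over $\mathbb C[\mathbb N\sigma]$ for $\sigma\in\Gamma_A$, and those over $\mathbb C[\mathbb NA]$ by [Ado, Section 3].

**Lemma 3.1.** *Let $Q$ be admissible.*

1. *$M_k(Q)$ is a connection on $U$, and on $U_\tau$ if $Q$ is a $\mathbb C[\mathbb N\sigma]$-module with $\sigma\subseteq\tau$.*
2. *$\widehat Q$ is a finitely generated $R$-module with an action of $G$, and $\mathcal S(Q)$ is its continuous dual. Both functors are exact.*
3. *If $Q$ is a $\mathbb C[\mathbb NJ]$-module, it has a finite filtration with quotients $Q(u+\mathbb NF,F)$, where $F$ is a face of $\operatorname{pos}(J)$. Both $M_k$ and $\widehat{\ \cdot\ }$ vanish on such a quotient if $u\notin\mathbb CF$.*

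*Proof.* Choose the good filtration with homogeneous generators. The symbol of $\theta_\ell$ is then $\sum_j\ell(a_j)x_j\partial_j$. By the definition of $U$ and the graded Nakayama lemma, $\mathcal O(U)\otimes\operatorname{gr}Q$ is finite over the $\mathcal O(U)$-algebra generated by these symbols. Hence $\mathcal O(U)\otimes Q$ is finite over $\mathcal O(U)[\theta]$. The same argument applies to $U_\tau$.

So $M_k(Q)$ is $\mathcal O$-coherent there, with fibre $\widehat Q/\mathfrak m^k\widehat Q$ at $x^0$. Its solutions form the dual of this fibre. Exactness follows from the flatness of $R$ and Matlis duality.

The filtration in (3) is a graded prime filtration. If $u\notin\mathbb CF$, choose $\ell$ that vanishes on $F$ but not at $u$. Then $\theta_\ell$ acts as a nonzero scalar. ∎

For $S\subseteq\Lambda$, write $S_J=\{u\in S:\operatorname{Re}u\in\operatorname{pos}(J)\}$.

**Lemma 3.2.** *If $S$ is a union of cosets of $\mathbb ZJ$, then $M_k(S_J,J)\to M_k(S,J)$ is an isomorphism.*

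*Proof.* Write $\operatorname{pos}(J)=\{\lambda_1\geq0,\dots,\lambda_r\ge0\}$ with integral linear forms $\lambda_i$, and put
$$S^i=\{u\in S:\operatorname{Re}\lambda_h(u)\ge0\text{ for }h\le i\}.\tag{3.1}$$
On $\mathbb C[x]\otimes\big(Q(S^{i-1},J)/Q(S^i,J)\big)$, the operator $\theta_{\lambda_i}$ is an invertible diagonal operator plus terms that raise $\lambda_i$ by at least $1$. It is therefore bijective. So all Tor groups of this module with $\mathbb C[\theta]/(\theta)^k$ vanish, and $M_k(S^i,J)\cong M_k(S^{i-1},J)$. ∎

We use this lemma to identify $\mathcal S(S,J)$ with $\mathcal S(S_J,J)$. For $p=(\sigma,\gamma)\in P$, put
$$\mathcal H_p=\widehat Q(\gamma_\sigma,\sigma),\qquad\mathcal S_p=\mathcal S(\gamma,\sigma).$$
By Lemma 3.1(3), $\widehat Q(\Lambda_\sigma,\sigma)=\bigoplus_\gamma\mathcal H_{(\sigma,\gamma)}$. For $q=(\sigma',\gamma')\le p$, projection onto the span of the $e_u$ with $u\in\gamma'_{\sigma'}$ induces a map $\mathcal H_p\to\mathcal H_q$. Thus $\mathcal H$ is a sheaf on $P$, and $G$ acts on it by automorphisms.

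Let $\gamma^\circ$ be the set of $u\in\gamma$ whose real part lies in the relative interior of $\operatorname{pos}(\sigma)$.

**Proposition 3.3.** *The sheaf $\mathcal H$ is pure, and $K_p:=K_p(\mathcal H)$ has dimension $\kappa_p$. The kernel of $\mathcal H_p\to\mathcal H(\partial p)$ is $\widehat Q(\gamma^\circ,\sigma)$. The $D$-modules $M_k(\gamma,\sigma)$ are regular holonomic.*

*Proof.* The module $Q(\gamma_\sigma,\sigma)$ is spanned by the lattice points of a translated cone, so it is Cohen–Macaulay [BG]. It is graded, with $\partial_j$ in degree $1$ for $j\in\sigma$, and it has multiplicity $\operatorname{vol}_{\mathbb Z\sigma}(\sigma)$.

The operator $\theta_\ell$ depends only on $\ell|_{\mathbb C\sigma}$. As $\ell$ runs over a basis of $(\mathbb C\sigma)^*$, the leading terms at $x^0$ form a linear system of parameters. Hence $\mathcal H_p$ is free over $R_\sigma$ of rank $\operatorname{vol}_{\mathbb Z\sigma}(\sigma)$.

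The sequence
$$0\to Q(\gamma^\circ,\sigma)\to Q(\gamma_\sigma,\sigma)\to\varprojlim_{\sigma'\subsetneq\sigma}Q(\gamma_{\sigma'},\sigma')\to0$$
is exact in each degree. Tensoring with $R$ turns its last term into $\mathcal H(\partial p)$. This proves purity and identifies the kernel. Comparing ranks in Lemma 2.3 shows that the numbers $\dim K_p$ satisfy (2.2).

By Lemmas 3.1(3) and 3.2, $M_k(\gamma,\sigma)$ is an iterated extension of quotients of homogeneous hypergeometric systems. These are regular by [Ho]. ∎

To pass from these regular systems to $M_A(\beta)$ we need a growth estimate. In the next proof, $C$ denotes constants that do not depend on $u$ or $N$.

**Lemma 3.4.** *Let $\sigma\subseteq\tau$, let $\Phi\in\mathcal S(\Lambda,\sigma)$, and let $\ell$ be a real linear form equal to $1$ on $\sigma$. Locally uniformly on the universal cover of $U_\tau$,*
$$|\Phi_u|\le C^NN^{\operatorname{Re}\ell(u)}\qquad\text{for all }u\in\Lambda\text{ and }N\ge1+\|u\|.\tag{3.2}$$

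*Proof.* Replace $\Phi$ by the column vector formed by a basis of the finite-dimensional space $R\Phi$.

Each $u\in\Lambda_\sigma$ has the form $u_0+Aw$, with $u_0$ in a fixed finite set and $w\in\mathbb N^\sigma$. Here $|w|=\ell(u-u_0)\le CN$. Cauchy's inequality for $\Phi_u=\partial^w\Phi_{u_0}$ gives $|\Phi_u|\le C^{|w|+1}w!$, which implies (3.2).

We now use descending induction on the sets (3.1), taken for $S=\Lambda$ and $J=\sigma$. Assume (3.2) on $S^i$, and let $\lambda=\lambda_i$. For $u\in S^{i-1}\setminus S^i$ we have
$$(\lambda(u)-B)\Phi_u=-\sum_{j\in\sigma}\lambda(a_j)x_j\Phi_{u+a_j},$$
where $B$ is the nilpotent matrix of $\theta_\lambda$. Iterate this relation until the index reaches $S^i$. There are at most $C^N$ resulting terms, each obtained in some number $m\le CN$ of steps.

The values of $\lambda$ at these $m$ steps are distinct elements of $\mathbb Z-\lambda(\beta)$ with negative real part. So the coefficient of the term has norm at most $C^m/m!$. Its final index $v$ satisfies $1+\|v\|\le CN$ and $\ell(v)=\ell(u)+m$. The term is therefore bounded by $C^NN^{\operatorname{Re}\ell(u)}N^m/m!$, and $N^m/m!\le e^N$. ∎

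For $\sigma\subseteq J$ and $\Phi\in\mathcal S(\Lambda,\sigma)$, define
$$(\operatorname{ext}^J\Phi)_u=\sum_{\mathbf k\in\mathbb N^{J\setminus\sigma}}\frac{x^{\mathbf k}}{\mathbf k!}\,\Phi_{u+A\mathbf k}\qquad(u\in\Lambda).\tag{3.3}$$
Since $\sigma$ is a face missing the origin, we can choose $\ell$ in Lemma 3.4 with $\ell(a_j)\le1-\delta$ for all $j\notin\sigma$, where $\delta>0$. Taking $N=C(1+|\mathbf k|)$ bounds the general term by $C_u^{|\mathbf k|+1}(1+|\mathbf k|)^{-\delta|\mathbf k|}$. So (3.3) converges absolutely and locally uniformly on the universal cover of $U_\tau$, for each $\tau\supseteq\sigma$.

Termwise differentiation shows that $\operatorname{ext}^J$ is an $R$-linear map $\mathcal S(\Lambda,\sigma)\to\mathcal S(\Lambda,J)$. It commutes with $G$. We write $\operatorname{ext}=\operatorname{ext}^A$.

**Remark 3.5.** Let $\Phi\in\mathcal S_p$, extended by zero outside $\gamma$.

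1. If $\sigma\subseteq\sigma'\in\Gamma_A$, then $\operatorname{ext}\operatorname{ext}^{\sigma'}\Phi=\operatorname{ext}\Phi$, by rearranging the series. On $\Lambda_{\sigma'}$, the family $\operatorname{ext}^{\sigma'}\Phi$ is the extension of $\Phi|_{\gamma_\sigma}$ by zero. Thus $\operatorname{ext}^{\sigma'}$ is dual to the restriction map of $\mathcal H$.
2. If $F\supseteq\sigma$ is a face of $\operatorname{pos}(A)$, then on $\Lambda_A$ the family $\operatorname{ext}\Phi$ is the extension of $(\operatorname{ext}^F\Phi)|_{\Lambda_F}$ by zero.

Both statements about supports hold because a sum of vectors of a cone lies in a face only if every summand does.

## 4. Reduction to regular systems

We use one more known result. The module $M_1(\Lambda,A)$ is the top twisted de Rham cohomology of the torus for the function $t^{-\beta}\exp(\sum_jx_jt^{a_j})$. For every $\beta$, its rank on $U$ is $\operatorname{vol}_{\mathbb Z^d}(A)$ ([AS]; see also [Fu, Theorem 0.5]).

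**Theorem 4.1.** *For every $A$ and $\beta$ there is a $G$-equivariant isomorphism of $R$-modules*
$$\widehat Q(\mathbb NA-\beta,A)\cong H^0_Z(\mathcal H).$$
*Under it, the functional defined by $\Phi\in\mathcal S_p$ is the restriction of $\operatorname{ext}\Phi$ to $\mathbb NA-\beta$. In particular, $V^*\cong\overline{H^0_Z(\mathcal H)}$ as representations of $G$.*

*Proof.* By Remark 3.5(1), the duals of the maps $\operatorname{ext}:\mathcal S_p\to\mathcal S(\Lambda_A,A)$ define an equivariant map
$$\rho:\widehat Q(\Lambda_A,A)\to H^0(\mathcal H).$$

*Step 1: $\rho$ is surjective.* We show that its dual is injective.

We have $H^0(\mathcal H)=\widehat{Q^0}$, where $Q^0=\varprojlim_\sigma Q(\Lambda_\sigma,\sigma)$ has a basis $(e_u)_{u\in\Lambda_A}$. This module embeds in $\bigoplus_\tau\widehat Q(\Lambda_\tau,\tau)$. So every continuous functional on it is given by families $\Phi^\tau\in\mathcal S(\Lambda,\tau)$, and its value on $e_u$ is
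$$\sum_{\tau:\,u\in\Lambda_\tau}\Phi^\tau_u(x^0).\tag{4.1}$$
Suppose that $\sum_\tau\operatorname{ext}\Phi^\tau=0$. We must show that (4.1) vanishes for each $u\in\Lambda_A$.

Continue the solutions along the path $\varepsilon x^0$, $0<\varepsilon\le1$, which stays in $U$. The operator $E_{\ell_\tau}$ is the Euler operator in the variables $x_\tau$. Hence
$$\Phi^\tau_v(\varepsilon x^0)=\varepsilon^{-\ell_\tau(v)}\big(\varepsilon^{\theta_{\ell_\tau}}\Phi^\tau\big)_v(x^0),$$
where $\varepsilon^{\theta_{\ell_\tau}}\Phi^\tau$ is a polynomial in $\log\varepsilon$.

Put $\nu=\max_\tau\ell_\tau(\operatorname{Re}u)$. The maximum is attained exactly at those $\tau$ with $u\in\Lambda_\tau$. In $\varepsilon^\nu(\operatorname{ext}\Phi^\tau)_u(\varepsilon x^0)$, the term of index $\mathbf k$ carries a power of $\varepsilon$ whose exponent has real part
$$\nu-\ell_\tau(\operatorname{Re}u)+|\mathbf k|-\ell_\tau(A\mathbf k)\ \ge\ \nu-\ell_\tau(\operatorname{Re}u)+\delta|\mathbf k|.$$
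This is zero if $\mathbf k=0$ and $u\in\Lambda_\tau$. Otherwise it is bounded below by a positive constant. By absolute convergence,
$$\sum_{\tau:\,u\in\Lambda_\tau}\varepsilon^\nu\Phi_u^\tau(\varepsilon x^0)\longrightarrow0\qquad(\varepsilon\to0).$$
The left side is a finite linear combination of functions $\varepsilon^{iy}(\log\varepsilon)^m$ with $y$ real. Such a combination tends to zero only if it vanishes identically. Setting $\varepsilon=1$ shows that (4.1) is zero.

*Step 2: $\rho$ is injective.* Its target has rank $\sum_\tau\operatorname{vol}_{\mathbb Z^d}(\tau)=\operatorname{vol}_{\mathbb Z^d}(A)$ over $R$. Its source is generated by that many elements, by Lemma 3.2, the rank formula above and Nakayama's lemma. A surjection from a free module onto a module of the same rank is injective, so $\rho$ is an isomorphism.

*Step 3: passage to $S_0=\mathbb NA-\beta$.* Consider pairs $(F,\eta)$, where $F$ is a face of $\operatorname{pos}(A)$ and $\eta\subseteq\Lambda\cap\mathbb CF$ is a coset of $\mathbb ZF$. Call the pair *bad* if $\eta\cap S_0=\emptyset$. Put
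$$S_1=S_0\cap\Lambda_A,\qquad S_2=\Lambda_A\setminus\bigcup_{(F,\eta)\text{ bad}}\eta_F.$$
Then $S_1\subseteq S_2$, and $Q(S_2,A)$ is the kernel of the projection $Q(\Lambda_A,A)\to\bigoplus_{\text{bad}}Q(\eta_F,F)$.

Apply Steps 1 and 2 to the configuration $F$, with lattice $\mathbb ZF$ and with $\eta$ in place of $\Lambda$. (The case $F=\emptyset$ is trivial.) They show that $\mathcal S(\eta_F,F)$ is the sum of the spaces $\operatorname{ext}^F\mathcal S_{(\sigma,\gamma)}$ with $\sigma\subseteq F$ and $\gamma\subseteq\eta$. By (2.1), the pairs $(\sigma,\gamma)$ that arise in this way from a bad pair are exactly those outside $Z$. Remark 3.5(2) now gives
$$\rho\big(\widehat Q(S_2,A)\big)=H^0_Z(\mathcal H).$$

It remains to see that $\widehat Q(S_1,A)\to\widehat Q(S_i,A)$ is bijective for $i=0,2$. By Lemma 3.1, it suffices to show that $S_i\setminus S_1$ contains no set $u+\mathbb NF$ with $u\in\mathbb CF$. Any such set meets $\eta_F\subseteq\Lambda_A$, where $\eta=u+\mathbb ZF$.

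For $i=0$, this is already a contradiction. For $i=2$, it shows that $(F,\eta)$ is not bad, so there is some $v\in\eta\cap S_0$. The sets $u+\mathbb NF$, $v+\mathbb NF$ and $\eta_F$ have a common point. That point lies in $S_1$, which is again a contradiction. ∎

## 5. Global monodromy computation

The group $G$ acts on $\mathcal H$ by automorphisms. We now show that its image satisfies no further linear constraint.

**Theorem 5.1.** *The image of $G$ spans $\operatorname{End}(\mathcal H)$ as an $R$-module.*

*Proof.* Let $\mathbb B\subseteq\operatorname{End}(\mathcal H)$ be this span. Fix $p=(\sigma,\gamma)$, and let $P'$ be the set of $q\in P$ whose face has dimension at most $\dim\sigma$. Put $\mathcal H_p^\circ=\ker(\mathcal H_p\to\mathcal H(\partial p))$. We shall prove:

(∗) *For every $R$-linear map $\psi:\mathcal H_p\to\mathcal H_p^\circ$, some element of $\mathbb B$ acts as $\psi$ on $\mathcal H_p$ and as zero on $\mathcal H_q$ for all $q\in P'\setminus\{p\}$.*

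This implies the theorem. List $P$ in order of nondecreasing dimension. If an endomorphism of $\mathcal H$ vanishes at all elements listed before $p$, it maps $\mathcal H_p$ into $\mathcal H_p^\circ$. By (∗), we can subtract an element of $\mathbb B$ so that it vanishes at $p$ as well.

The image of $\mathbb B$ in $\bigoplus_{q\in P'}\operatorname{End}_R(\mathcal H_q)$ is $\mathfrak m$-adically closed, by Krull's intersection theorem. So it suffices to prove (∗) modulo $\mathfrak m^k$, for each $k$.

*A submodule.* For $q=(\sigma',\gamma')\in P'$, put $M_q=M_k(\gamma',\sigma')$. Choose an $R_{\sigma'}$-basis $v_{q,1},\dots,v_{q,r_q}$ of $\mathcal H_q$. Let
$$M=\bigoplus_{q\in P'}M_q^{\,r_q},$$
and regard $v=(v_{q,i})$ as one vector in the fibre of $M$ at $x^0$.

The subspace $\mathbb Bv$ of this fibre is stable under $G$ and $R$. The module $M$ is regular by Proposition 3.3. By Deligne's correspondence [De], $\mathbb Bv$ is therefore the fibre of an algebraic subconnection of $M|_U$. Let $N\subseteq M$ be the preimage of this subconnection. It is an $R$-stable $D$-submodule with fibre $\mathbb Bv$.

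*Localization.* Put $\partial_\sigma=\prod_{j\in\sigma}\partial_j$. We claim that $(M/N)[\partial_\sigma^{-1}]=0$.

If $\sigma'\ne\sigma$, there is some $j\in\sigma\setminus\sigma'$, and $\partial_j$ is locally nilpotent on $M_q$. If $\sigma'=\sigma$, then $\partial_\sigma$ is invertible on $M_q$. Hence
$$\overline{M[\partial_\sigma^{-1}]}=\bigoplus_{q=(\sigma,\gamma')}L_q^{\,r_q},\qquad L_q=M_1(\gamma',\sigma).$$

After Fourier transform, $L_q$ is the direct image of a rank one connection under the closed embedding
$$\operatorname{Spec}\mathbb C[\mathbb Z\sigma]\hookrightarrow\operatorname{Spec}\mathbb C[\partial][\partial_\sigma^{-1}].$$
The exponent of this connection is the class $\gamma'\in\mathbb C\sigma/\mathbb Z\sigma$; compare the proof of [SW, Theorem 5.1]. By Kashiwara's equivalence, the $L_q$ are simple, pairwise nonisomorphic $D[\partial_\sigma^{-1}]$-modules with only scalar endomorphisms.

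Suppose that the image of $N[\partial_\sigma^{-1}]$ in this semisimple module were proper. Then for some $q$, a map $M\to L_q$ of the form $m\mapsto\sum_ic_i\overline{m_{q,i}}$ would kill $N$, with scalars $c_i$ not all zero. Taking fibres gives $\sum_ic_i\overline{v_{q,i}}=0$ in $\overline{\mathcal H_q}$. This is impossible, since the $v_{q,i}$ form a basis. So the image is everything. As $\mathfrak m$ acts nilpotently and $N$ is $R$-stable, the claim follows.

*Interior monomials.* For each $i\le r_p$, consider the composite
$$M_k(\gamma^\circ,\sigma)\to M_p\to M/N$$
through the $i$-th copy of $M_p$. The module $Q^\circ=Q(\gamma^\circ,\sigma)$ is finitely generated. By the claim, the composite factors through $M_k(Q^\circ/\partial_\sigma^mQ^\circ)$ for large $m$.

In a prime filtration of $Q^\circ/\partial_\sigma^mQ^\circ$, each quotient is $Q(u+\mathbb N\sigma',\sigma')$ with $\sigma'$ a proper face of $\sigma$ and $u\in\gamma^\circ$. Such a $u$ does not lie in $\mathbb C\sigma'$. By Lemma 3.1(3) and right exactness, $M_k(Q^\circ/\partial_\sigma^mQ^\circ)=0$.

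Thus $N$ contains the image of $M_k(\gamma^\circ,\sigma)^{r_p}$. Take fibres and recall that $\mathcal H_p^\circ=\widehat Q(\gamma^\circ,\sigma)$. We find that $\mathbb Bv$ contains the vector with entries $\psi(v_{p,i})$ at $p$ and zero elsewhere. This is (∗) modulo $\mathfrak m^k$. ∎

We can now state the main result, in terms of the combinatorial data of Notation 2.4.

**Theorem 5.2.** *For every $A$ and every $\beta\in\mathbb C^d$ there is an isomorphism of vector spaces*
$$V^*\cong\bigoplus_{p\in P}I_p\otimes\mathbb C^{\kappa_p}$$
*under which the linear span of the monodromy group is*
$$\bigoplus_{p,q\in P}H_{pq}\otimes\operatorname{Hom}(\mathbb C^{\kappa_p},\mathbb C^{\kappa_q}).$$
*Moreover:*

1. *The monodromy invariant subspaces of $V$ correspond bijectively to the families of subspaces $W_p\subseteq I_p$, indexed by the $p$ with $\kappa_p>0$, such that $H_{pq}W_p\subseteq W_q$ for all such $p,q$. The subspace attached to a family is the annihilator of $\bigoplus_pW_p\otimes\mathbb C^{\kappa_p}$.*
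2. *The composition factors of $V$ are the representations $K_p^*$ with $\kappa_p>0$. They are pairwise nonisomorphic. The factor $K_p^*$ has dimension $\kappa_p$ and multiplicity $\dim I_p$, and it is a quotient of the monodromy representation of the regular system $M_1(\gamma,\sigma)$.*

*Proof.* By Lemma 2.3 and Proposition 3.3, $\mathcal H\cong\bigoplus_p\mathcal L^p\otimes\mathbb C^{\kappa_p}$. Theorem 4.1 then gives the decomposition of $V^*$. The ring $R$ acts on $V^*$ by scalars. So, by Theorem 5.1, the span of $G$ in $\operatorname{End}(V^*)$ is the image of $\operatorname{End}(\mathcal H)$, which is the stated algebra.

This algebra contains $\bigoplus_p\operatorname{id}\otimes\operatorname{End}(\mathbb C^{\kappa_p})$. Its invariant subspaces therefore have the form $\bigoplus_pW_p\otimes\mathbb C^{\kappa_p}$, and (1) follows.

By Lemma 2.3 and Theorem 5.1, the nonzero $K_p$ are pairwise nonisomorphic irreducible representations of $G$, and every composition factor of $V^*$ is one of them. Let $e\in\operatorname{End}(\mathcal H)$ be the projection onto one copy of $\mathcal L^p$. Then $\dim eK_q=\delta_{pq}$. So the multiplicity of $K_p$ in $V^*$ is $\dim eV^*=\dim I_p$, which is positive by (2.3). Finally, $K_p\subseteq\overline{\mathcal H_p}$ by definition. ∎

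**Example 5.3.** Take
$$A=\begin{pmatrix}1&1&1&1\\0&1&3&4\end{pmatrix},\qquad\beta=(1,2),$$
the rank jump found in [ST]. The poset $P$ has one element for each of the faces $\emptyset$, $\{1\}$, $\{4\}$ and $\tau$. The numbers $\kappa_p$ are $1,0,0,3$, and $Z=P\setminus\{\emptyset\}$.

Here $H_Z^0(\mathcal L^\emptyset)=\mathfrak m$, so $I_\emptyset=\mathfrak m/\mathfrak m^2$ and $\dim V=2+3=5$. A morphism $\mathcal L^\tau\to\mathcal L^\emptyset$ is multiplication by a series that vanishes on both rays, hence lies in $\mathfrak m^2$. A morphism in the other direction sends $\mathfrak m$ into $\mathfrak m$. So $H_{\tau\emptyset}=H_{\emptyset\tau}=0$, while $H_{\emptyset\emptyset}=\mathbb C$. The monodromy spans $\mathbb C\times\operatorname{Mat}_3(\mathbb C)$, and $V$ is semisimple.

## 6. Monodromy invariant subspaces corresponding to faces of $\Delta_A$

The first corollary is [FF, Conjecture 5.1], with its nonresonance hypothesis removed. The terms *very generic* and $\Gamma$-series are used as in [FF, Section 3].

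**Corollary 6.1.** *For every $\beta$ and every facet $\tau\in\Gamma_A$, the space $V$ has an invariant subspace $S_\tau$ of dimension $\operatorname{vol}_{\mathbb Z^d}(\tau)$ whose elements continue analytically along all paths in $\{\mathcal E_\tau\ne0\}$. If $T$ is a regular triangulation refining $\Gamma_A$ and $\beta$ is very generic, then $S_\tau$ is spanned by the $\Gamma$-series attached to the simplices of $T$ contained in $\tau$.*

*Proof.* Put $r=\operatorname{vol}_{\mathbb Z^d}(\tau)$. The image $N$ of $H_Z^0(\mathcal H)$ in $\widehat Q(\Lambda_\tau,\tau)\cong R^r$ is $G$-stable and has rank $r$. Let $R\to\mathbb C[[z]]$ be restriction to a general line through the origin. The image $N'$ of $N$ in $\mathbb C[[z]]^r$ is free of rank $r$. So $N'/zN'$ is an $r$-dimensional quotient representation of $V^*$. Let $S_\tau\subseteq V$ be its dual.

Each element of $S_\tau$ is a continuous functional on $N$, and extends to one on $R^r$. By Theorem 4.1, it equals $(\operatorname{ext}\Phi)_{-\beta}$ for some $\Phi\in\mathcal S(\Lambda,\tau)$. This function continues along all paths in $U_\tau$.

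A very generic $\beta$ is nonresonant. Then $N=R^r$ and
$$S_\tau=\{(\operatorname{ext}\Phi)_{-\beta}:\Phi\in\mathcal S(\Lambda,\tau),\ \mathfrak m\Phi=0\}.$$
Take $x^0$ in the common domain of convergence of the $\Gamma$-series for $T$. Let $v$ be the exponent of one attached to a simplex in $\tau$, and put
$$\Psi_u=\sum_{w\in v+\mathbb Z^n,\ Aw=-u}\frac{x^w}{\Gamma(w+1)}\qquad(u\in\Lambda).$$
Setting $x_j=0$ for $j\notin\tau$ gives a family $\Phi\in\mathcal S(\Lambda,\tau)$ killed by $\mathfrak m$. Taylor's formula says that $\Psi=\operatorname{ext}\Phi$. So the given series $\Psi_{-\beta}$ lies in $S_\tau$. There are $r$ such series, and they are linearly independent by [FF, Theorem 3.1]. ∎

**Corollary 6.2.** *If $A$ is not homogeneous, then $V$ is reducible for every $\beta$.*

*Proof.* Suppose that $V$ is irreducible. By Theorem 5.2(2), exactly one $p$ has $\kappa_p>0$, and $\dim I_p=1$. By (2.2), this $p$ lies below every maximal element of $P$. By (2.3), there is only one maximal element. So $\Gamma_A$ has a single facet $\tau$, and $\mathbb Z\tau=\mathbb Z^d$. Each $\ell_\tau(a_j)$ is then an integer in $(0,1]$, so $A$ is homogeneous. ∎

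The homogeneous case is settled in [SW], so irreducibility is now decided for all $A$ and $\beta$. This criterion was derived from the conjecture in [FF, Theorem 5.7].

For nonresonant parameters, the main features of $V$ can be read from $P$ and from the toric varieties $X_\sigma$.

**Theorem 6.3.** *Let $\beta$ be nonresonant.*

1. *For $p=(\sigma,\gamma)$ with $\kappa_p>0$, the multiplicity of $K_p^*$ in $V$ is $\dim IH^*(X_\sigma)$.*
2. *The irreducible invariant subspaces of $V$ are exactly the spaces*
$$V_p=\{(\operatorname{ext}\Phi)_{-\beta}:\Phi\in\mathcal S_p,\ \mathfrak m\Phi=0\},\qquad p\text{ minimal in }P.$$
*The space $V_p$ is isomorphic to the solution space of the nonresonant regular system $M_\sigma(-u)$, for any $u\in\gamma$.*
3. *$V$ is a direct sum of indecomposable representations, one for each connected component of $P$.*
4. *$V$ is semisimple if and only if $\beta\notin\mathbb Z^d+\mathbb C\sigma$ for every $\sigma\in\Gamma_A$ that is not a facet.*

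*Proof.* Here $Z=P$, and every face that occurs in $P$ is interior. So (1) follows from Theorem 5.2 and Remark 2.2(2).

(2) If $p$ is minimal, then $K_p=\overline{\mathcal H_p}\neq0$. By purity, $V^*\to K_p$ is surjective, and its dual is the inclusion of $V_p$. Minimality of $p$ means that $-u$ is nonresonant for $\sigma$. Theorem 4.1, applied to $\sigma$, identifies $K_p^*$ with the solutions of $M_\sigma(-u)$.

It remains to show that an invariant subspace $W=\bigoplus_q W_q\otimes\mathbb C^{\kappa_q}$ of $V^*$ that surjects onto $K_p$ for all minimal $p$ equals $V^*$. Call a section of $\mathcal L^p$ *primitive* if its value at $p$ generates $\mathcal L_p^p$. For each minimal $p$, the space $W_p$ contains the class of a primitive section $s^p$.

Put $\mathcal L=\bigoplus_{p\text{ minimal}}\mathcal L^p$ and $s=(s^p)$. At every $t\in P$, the element $s_t$ is part of a basis of $\mathcal L_t$, because it restricts to a generator at a minimal element below $t$.

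Given $q$ and $s'\in H^0(\mathcal L^q)$, we construct a morphism $\mathcal L\to\mathcal L^q$ with $s\mapsto s'$, by induction on $P$. At $t$, send $s_t$ to $s'_t$. Send the other basis vectors to lifts of their prescribed images in $\mathcal L^q(\partial t)$. By Theorem 5.2(1), the class of $s'$ lies in $W_q$ whenever $\kappa_q>0$. Hence $W=V^*$.

(3) The module $H^0(\mathcal H)$ is a direct sum over the components of $P$. Suppose that the corresponding summand of $V^*$ for one component splits as $W'\oplus W''$. For each minimal $p$ in this component, at least one of $W'_p$ and $W''_p$ contains the class of a primitive section.

Let $p,q$ be minimal elements, possibly equal, below a common maximal element $t$. We claim that $W'_p$ and $W''_q$ cannot both contain such classes. By Remark 2.2(3), the sections of $\mathcal L^q$ that vanish away from $t$ form a nonzero direct summand of $H^0(\mathcal L^q)$. So one of them, say $\omega$, has nonzero class in $I_q$.

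If $s$ is a primitive section of $\mathcal L^p$, then $s_t$ is part of a basis of $\mathcal L^p_t$. So there is a morphism $\mathcal L^p\to\mathcal L^q$ that vanishes away from $t$ and sends $s$ to $\omega$. The same holds for a primitive section of $\mathcal L^q$. The class of $\omega$ would then lie in $W'_q\cap W''_q=0$, which proves the claim.

Any two minimal elements of the component are linked by a chain of such pairs. Hence one of $W'$ and $W''$ surjects onto $K_p$ for every minimal $p$ in the component. By the argument for (2), it is the whole summand.

(4) The condition says that all elements of $P$ are maximal. In that case $V=\bigoplus_pV_p$. Otherwise, some minimal $p$ is not maximal. Its face is interior, so it lies in at least two facets, and $\dim I_p\ge2$ by (2.3). Thus $K_p^*$ occurs at least twice as a composition factor of $V$. By (2), it occurs only once in the sum of the irreducible subspaces. ∎

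**Example 6.4.** Let $A$ have columns $(1,0),(1,1),(0,1)$, and let $\beta=(b,b)$ with $b\notin\mathbb Z$. This parameter is nonresonant. The poset $P$ has one element over the vertex $\{2\}$, with $\kappa=1$, and two maximal elements, with $\kappa=0$. Hence $V^*\cong H^*(\mathbb P^1)$, and $V$ is indecomposable of length two. The nonsplit extension comes from the logarithmic solution of Kummer's equation with $c=1$.

Each facet here contains exactly $d$ columns. So the splitting into lines in [FF, Corollary 5.3] needs the condition of Theorem 6.3(4), and nonresonance alone is not enough.

**Example 6.5.** Let $A$ consist of the eight points $(\pm1,\pm1,\pm1)$, in the lattice they generate, and let $\beta=0$. Then $P=\Gamma_A$. A square facet has volume $2$ and $g=2$, so (2.2) gives $\kappa_p=0$ for all $p\neq\emptyset$.

Thus $V^*\cong IH^*(X_\emptyset)$, where $X_\emptyset$ is a toric threefold with six nodes and even intersection Betti numbers $1,5,5,1$. The twelve composition factors of $V$ are all trivial, and $V$ has a single invariant line. Yet $M_A(0)$ has nonresonant parameter, so it is an irreducible $D$-module.

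## References

[Ado] A. Adolphson, *Hypergeometric functions and rings generated by monomials*, Duke Math. J. 73 (1994).

[AS] A. Adolphson, S. Sperber, *On twisted de Rham cohomology*, Nagoya Math. J. 146 (1997).

[AET] K. Ando, A. Esterov, K. Takeuchi, *Monodromies at infinity of confluent A-hypergeometric functions*, arXiv:1312.6786.

[BBFK] G. Barthel, J.-P. Brasselet, K.-H. Fieseler, L. Kaup, *Combinatorial intersection cohomology for fans*, Tohoku Math. J. 54 (2002). Numbering as in arXiv:math/0002181.

[Be1] F. Beukers, *Irreducibility of A-hypergeometric systems*, arXiv:1007.4644.

[Be2] F. Beukers, *Monodromy of A-hypergeometric functions*, arXiv:1101.0493.

[BH] L. Borisov, R. P. Horja, *On the better behaved version of the GKZ hypergeometric system*, arXiv:1011.5720.

[BM] L. Borisov, A. Mavlyutov, *String cohomology of Calabi–Yau hypersurfaces via mirror symmetry*, Adv. Math. 180 (2003).

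[BrL] T. Braden, V. Lunts, *Equivariant-constructible Koszul duality for dual toric varieties*, Adv. Math. 201 (2006).

[BL] P. Bressler, V. Lunts, *Intersection cohomology on nonrational polytopes*, Compositio Math. 135 (2003).

[BG] W. Bruns, J. Gubeladze, *Divisorial linear algebra of normal semigroup rings*, Algebr. Represent. Theory 6 (2003).

[De] P. Deligne, *Équations différentielles à points singuliers réguliers*, Lecture Notes in Math. 163 (1970).

[Fa] J. Fang, *Composition series for GKZ-systems*, arXiv:1805.05604.

[FF] M.-C. Fernández-Fernández, *On the local monodromy of A-hypergeometric functions and some monodromy invariant subspaces*. Numbering as in arXiv:1607.04581.

[FM] J. Forsgård, L. F. Matusevich, *A Zariski theorem for monodromy of A-hypergeometric systems*, arXiv:2005.00275.

[Fu] L. Fu, *The stable GKZ hypergeometric $\mathcal D$-module*, arXiv:2602.16941.

[GKZ1] I. M. Gel'fand, M. M. Kapranov, A. V. Zelevinsky, *Hypergeometric functions and toric varieties*, Funct. Anal. Appl. 23 (1989).

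[GKZ2] I. M. Gel'fand, M. M. Kapranov, A. V. Zelevinsky, *Generalized Euler integrals and A-hypergeometric functions*, Adv. Math. 84 (1990).

[GKZ3] I. M. Gel'fand, M. M. Kapranov, A. V. Zelevinsky, *Discriminants, resultants, and multidimensional determinants*, Birkhäuser (1994).

[Ho] R. Hotta, *Equivariant D-modules*, arXiv:math/9805021.

[MH] S.-J. Matsubara-Heo, *Global analysis of GG systems*, arXiv:2010.03398.

[MMW] L. F. Matusevich, E. Miller, U. Walther, *Homological methods for hypergeometric families*, J. Amer. Math. Soc. 18 (2005).

[RW] T. Reichelt, U. Walther, *Weight filtrations on GKZ-systems*, arXiv:1809.04247.

[Sa] M. Saito, *Irreducible quotients of A-hypergeometric systems*, Compos. Math. 147 (2011).

[SW] M. Schulze, U. Walther, *Resonance equals reducibility for A-hypergeometric systems*, Algebra Number Theory 6 (2012).

[SV] Š. Špenko, M. Van den Bergh, *Perverse schobers and GKZ systems*, arXiv:2007.04924.

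[ST] B. Sturmfels, N. Takayama, *Gröbner bases and hypergeometric functions*, in Gröbner Bases and Applications, Cambridge Univ. Press (1998).
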